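\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,parskip}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\makeatletter
\newtheorem*{rep@theorem}{\rep@title}
\newenvironment{reptheorem}[1]{\def\rep@title{Theorem \ref{#1}}\begin{rep@theorem}}{\end{rep@theorem}}
\makeatother

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\sm}{\smallsetminus}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}

\begin{document}
\title{Gropes from the relative Whitney trick}
\author{Claude}
\date{Autonomous unpublished manuscript}
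\keywords{link concordance, grope, solvable filtration, relative Whitney trick}

\begin{abstract}
We perform the relative Whitney trick of Davis, Orson and Park along gropes instead of disks. With this tool and one complementary construction, we prove that every $h$-solvable link bounds a grope of height $h+1.5$. This is a converse to a theorem of Cochran, Orr and Teichner with the smallest possible uniform loss of height, and it shows that their three concordance filtrations have the same intersection. We also give an algebraic condition equivalent to bounding a grope of a given integer height. Finally, we answer a question of Davis by showing that every link in a homology sphere is grope concordant, at any prescribed height, to a link in $S^3$. The latter link is unique up to grope concordance of that height in $S^3\times[0,1]$.
\end{abstract}

\maketitle

\section{Introduction}

A curve in the boundary of a $4$-manifold that bounds no embedded disk may still bound a \emph{grope}. This is an embedded surface with further surfaces attached along a symplectic basis of curves, and so on for a number of stages called the height. The derived series of the fundamental group gives strong obstructions to gropes of large height. It has been much less clear how to construct a grope when the obstructions vanish.

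We will construct gropes using the \emph{relative Whitney trick} of Davis-Orson-Park~\cite{DOP}. That move pushes one double point of a surface off the boundary of the $4$-manifold, along a triangle with one side in the boundary, and the price is a crossing change of the boundary link. We use it in two ways. First, we guide the move by a grope instead of a triangle, which turns a tower of relative Whitney disks into an embedded grope. Second, we run the move backwards, creating double points at the boundary in order to impose relations on the fundamental group. The resulting complements are nested, and their union has solvable fundamental group, so topological surgery is available there. After the surgery we run the move forwards again, along gropes, and recover the link we started with.

For a homology $3$-sphere $Y$, we write $X_Y$ for the contractible topological $4$-manifold that it bounds~\cite{Freedman,FQ}. In particular $X_{S^3}=B^4$.

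\subsection{Solvable links bound gropes}

Cochran-Orr-Teichner~\cite{COT} introduced three filtrations of concordance, indexed by half-integers. A link in $S^3$ belongs to $\G_h$ if it bounds a grope of height $h$ in $B^4$, and to $\W_h$ if it bounds a symmetric Whitney tower of height $h$. It belongs to $\F_h$ if it is \emph{$h$-solvable}, a condition on the equivariant intersection form of an auxiliary $4$-manifold which we recall in Definition~\ref{def:solvable}. By \cite[Theorems 8.11 and 8.12]{COT} and a result of Schneiderman~\cite[Corollary 2]{Schneiderman},
\[
\G_{h+2}\subseteq \W_{h+2}\subseteq \F_h;
\]
for links see also \cite{Cha,Otto,Davis}. The problem of how much geometry can be recovered from solvability goes back to these papers; see \cite[Section 1]{Schneiderman} and \cite[Section 1]{Jang}. Our first main result says that all but half a stage of the grope can be recovered.

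\begin{theorem}\label{thm:main}
Let $h\in\frac12\Z$ be positive. Every $h$-solvable link in a homology sphere $Y$ bounds a grope of height $h+1.5$ in $X_Y$.
\end{theorem}

\begin{corollary}
For every positive $h\in\frac12\Z$ we have $\G_{h+2}\subseteq \W_{h+2}\subseteq \F_h\subseteq \G_{h+1.5}$. Consequently $\bigcap_h\G_h=\bigcap_h\W_h=\bigcap_h\F_h$.
\end{corollary}

The closest earlier result is that an algebraically slice knot bounds a grope of height $2.5$~\cite[Section 8]{COT}. Gropes of large height were built for special families of knots by Cochran-Teichner~\cite{CT} and Horn~\cite{Horn}, but we know of no published lower bound for the height that tends to infinity with $h$. For every integer $n\ge 0$, Otto~\cite[Section 6]{Otto} found $n$-solvable links that bound no grope of height $n+2$. So the constant $1.5$ in Theorem~\ref{thm:main} cannot be improved.

\subsection{An algebraic description of the grope filtration}

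For integer $n$ we can say exactly what the missing half stage costs. An $n$-solution consists of slice disks in some $4$-manifold, together with surfaces $\ell_i,d_i$ in their complement. If $G$ is the fundamental group of this complement, then the fundamental group of each surface maps into $G^{(n)}$. Put $\A=G^{(n)}/G^{(n+1)}$. Then $d_i$ has a class in $H_2(\A)=\Lambda^2\A$, and we write $\theta(d_i)$ for its image in the coinvariants $(\Lambda^2\A)_G$. Call the $n$-solution \emph{special} if $\theta(d_i)=0$ and $d_i\cdot d_j=0\in\Z$ for all $i,j$.

\begin{theorem}\label{thm:special}
Let $n\ge0$ be an integer. A link in a homology sphere $Y$ bounds a grope of height $n+2$ in $X_Y$ if and only if it has a special $n$-solution.
\end{theorem}

For knots the extra condition can always be arranged when $n=1$, so in that case no height is lost.

\begin{corollary}\label{cor:three}
A knot is $1$-solvable if and only if it bounds a grope of height $3$.
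\end{corollary}

We do not determine here whether Theorem~\ref{thm:main} is sharp for knots when $h>1$.

\subsection{Grope concordance in homology cobordisms}

Two links are \emph{height $h$ grope concordant} in a cobordism if their components cobound disjoint annulus-like gropes of height $h$ in it~\cite[Definition 2.14]{Cha}. Davis~\cite{Davis} used the relative Whitney trick to connect any link in a homology sphere to a link in $S^3$ by a symmetric Whitney tower of any given height. He asked whether the same can be done with a grope~\cite[Question 1.4]{Davis}. We show that it can.

\begin{theorem}\label{thm:davis}
Let $L$ be a link in a homology sphere $Y$ and let $h\ge1$. Then $L$ is height $h$ grope concordant to a link in $S^3$, in a simply connected homology cobordism from $Y$ to $S^3$.
\end{theorem}

Moreover, the fundamental group of the cobordism is irrelevant, with no loss of height.

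\begin{theorem}\label{thm:homology}
If two links in homology spheres are height $h$ grope concordant in some homology cobordism, then they are so in a simply connected one. If a link in a homology sphere $Y$ bounds a grope of height $h$ in some homology ball, then it does so in $X_Y$.
\end{theorem}

A simply connected homology cobordism from $S^3$ to itself is homeomorphic to $S^3\times[0,1]$~\cite{Freedman}, which gives the following.

\begin{corollary}
For each $h\ge 1$, the natural map from links in $S^3$, modulo height $h$ grope concordance in $S^3\times[0,1]$, to links in homology spheres, modulo height $h$ grope concordance in homology cobordisms, is a bijection. In particular, a link in $S^3$ that is slice in a homology ball bounds gropes of every height in $B^4$.
\end{corollary}

\subsection{Comparison with earlier constructions}

Relative Whitney towers were introduced in \cite{DOP}. Their symmetric version, and the existence argument that we repeat as Lemma~\ref{lem:exist}, are due to Davis~\cite{Davis}. Both papers convert a relative tower into an ordinary Whitney tower. Schneiderman~\cite{Schneiderman} converts Whitney towers into gropes, but controls the class of the grope rather than its height. We control the height by tubing into iterated Clifford tori. This is a geometric form of the observation, used in \cite[Section 8]{COT}, that meridians of high stages of a tower lie deep in the derived series. The use of finger moves to simplify a fundamental group is due to Casson~\cite{Casson}.

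\subsection*{Organization of the paper}
Section~\ref{sec:trick} develops the relative Whitney trick along a grope, and Section~\ref{sec:davis} deduces Theorem~\ref{thm:davis}. In Section~\ref{sec:backwards} we run the trick backwards, and prove Theorem~\ref{thm:homology} and the integer case of Theorem~\ref{thm:main}. Section~\ref{sec:special} proves Theorem~\ref{thm:special}, Corollary~\ref{cor:three}, and the remaining case of Theorem~\ref{thm:main}. That last section uses the Clifford tori of Section~\ref{sec:trick}, but not the relative Whitney trick itself.

\subsection*{Notation and conventions}
Manifolds are topological and oriented. They are compact unless we say otherwise, and $4$-manifolds are connected. Surfaces are generically immersed and locally flat away from their double points. Normal bundles and transversality are provided by \cite[Chapter 9]{FQ}; see \cite[Section 2.1]{DOP}. We use finger moves, boundary twists and tubing as in \cite[Chapter 1]{FQ}, and ordinary Whitney disks are always framed. The derived series is $G^{(0)}=G$, $G^{(n+1)}=[G^{(n)},G^{(n)}]$.

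\section{The relative Whitney trick along a grope}\label{sec:trick}

We fix our terminology for gropes and towers, and then explain how to pass from a tower to a grope.

\subsection{Conventions for gropes}

A closed immersed surface is \emph{framed} if its normal bundle is trivial. A connected immersed surface with one boundary circle determines a framing of that circle, namely the one that extends over its normal bundle. We call the circle with this framing the \emph{framed boundary}. It is unchanged if the surface is tubed into a closed framed surface, or tubed to itself along a Whitney arc.

A \emph{disk-like grope} of height $0$ is a circle. Now let $k\ge 0$ be an integer. Take a connected surface with one boundary circle, called the \emph{base}, and a symplectic basis of curves $a_i,b_i$ on it. Genus zero is allowed. Attaching gropes of height $k$ to all these curves gives a disk-like grope of height $k+1$. Attaching gropes of height $k$ to the $a_i$, and of height $k+1$ to the $b_i$, gives one of height $k+1.5$. The basis curves in a grope to which nothing is attached are its \emph{tips}.

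If $A$ is a surface and $h\ge1$, an \emph{$A$-like grope} of height $h$ is obtained by replacing finitely many disjoint interior disks of $A$ with disk-like gropes of height $h$. A link \emph{bounds a grope} if it bounds an $A$-like grope with $A$ a disjoint union of disks.

A grope in a $4$-manifold is always embedded and framed. The second condition means that whenever a surface is attached along a curve $c$ of the previous stage, its framed boundary is given by the normal direction to $c$ in that stage. Such a grope has a standard neighbourhood, which contains any number of disjoint parallel copies of it~\cite[Section 2.1]{FQ}.

\begin{remark}\label{rmk:substitute}
The height of a grope can be lowered by deleting upper stages. Suppose that small disks in the surfaces of a grope of height $h$ are replaced with gropes of height at least $h+1$ having the same framed boundaries, and that no intersections are created. Then the result contains a grope of height $h$ with the original boundary.
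\end{remark}

\subsection{Towers}

Let $Y$ be a boundary component of a $4$-manifold $W$, and let $p$ be a double point of a surface $S$ in $W$. A \emph{relative Whitney disk} for $p$ is an immersed triangle $\Delta$ with a corner at $p$. Its two \emph{fixed sides} run in $S$, leaving $p$ along different sheets and ending on $S\cap Y$. Its \emph{free side} is an embedded arc in $Y$ with interior disjoint from $S$.

The relative Whitney trick~\cite[Section 2.2]{DOP} deletes from $S$ a strip around the first fixed side. It glues in two parallel copies of $\Delta$, extended slightly past the second fixed side and joined there by another strip. The copies are pushed off tangent to $S$ along the first side and normal to $S$ along the second. No framing condition is needed, because the fixed sides together form an arc. The trick is a regular homotopy that removes $p$. In $Y$ it is a finger move along the free side, whose twisting is determined by the framed boundary of $\Delta$.

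\begin{definition}
A \emph{tower} of height $k$ on a properly immersed surface $A\subseteq W$ is a union $R=R_0\cup\dots\cup R_k$ with $R_0=A$, such that for $1\le j\le k$:
\begin{itemize}[leftmargin=0.9cm]
\item $R_j$ is a finite collection of Whitney disks and relative Whitney disks with disjointly embedded boundaries, and each double point of $R_{j-1}$ is a corner of exactly one of them;
\item $R_j$ meets $R_{j-1}$ only along its boundary, and is disjoint from $R_i$ for $i<j-1$.
\end{itemize}
The tower is \emph{relative} if all the disks are relative Whitney disks.
\end{definition}

Here double points of a stage include intersections between different components. Heights of towers are counted from $0$, as in \cite{Davis}. This differs by one from the indexing of $\W_h$, which plays no role in our proofs.

Let $R$ be a relative tower, and fix a normal framing of $A$. Perform the relative Whitney trick along the disks of $R_k$, then along the resulting disks of $R_{k-1}$, and so on, ignoring any interior intersections that arise. Regular homotopies carry normal framings along, so this process turns $A\cap Y$ into a framed link $J(R)\subseteq Y$. This link does not change if the disks of $R_k$ are exchanged for others with the same framed boundaries.

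\subsection{From towers to gropes}

Let $\Delta$ be a disk of $R_j$, with $j\ge1$, and let $p$ be a double point of $R_{j-1}$ at a corner of $\Delta$. Choose coordinates $(z,w)\in\mathbb{C}^2$ near $p$ in which $R_{j-1}$ is the union of the axes and $\Delta$ is the quadrant $z,w\in\mathbb{R}_{\ge0}$. For small $s>0$, the Clifford torus $T_s=\{|z|=|w|=s\}$ is framed and meets $R$ only at $(s,s)\in\Delta$. The two disks
\[
\{z=-s,\ |w|\le s\}\qquad\text{and}\qquad\{|z|\le s,\ w=-s\}
\]
are framed caps for a symplectic basis of $T_s$. Each cap misses $\Delta$ and crosses $R_{j-1}$ once. The capped tori for different values of $s$ are disjoint.

Suppose that a sheet crosses $\Delta$ at a point $x$. Tube that sheet into $T_s$, using the normal circle bundle of $\Delta$ over an arc from $x$ to $(s,s)$, as in Norman's trick~\cite{Norman}. We call this a \emph{Clifford move}. It removes $x$, preserves framed boundaries, and adds to the sheet one handle with two caps.

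\begin{lemma}\label{lem:clifford}
Let $R$ be a tower of height $j\ge1$. Let $C$ be a compact set disjoint from $R_0\cup\dots\cup R_{j-1}$, such that each disk of $R_j$ stays connected when the double points and the points of $C$ are deleted. Suppose that near each of the interior points $x_1,\dots,x_r$ of $R_j$, the set $C$ is a sheet crossing $R_j$ transversely. Then small disks about the $x_i$ in these sheets can be replaced with disjoint gropes of height $j$ having the same framed boundaries. The gropes lie in any given neighbourhood of $R$ and are otherwise disjoint from $R\cup C$.

The same holds if the $x_i$ are double points of $R_j$ outside $C$, with one sheet chosen at each.
\end{lemma}

\begin{proof}
Perform a Clifford move at each $x_i$. Use tori of distinct radii, small enough that the capped tori miss $C$. Use disjoint arcs in $R_j$ that avoid $C$ and the double points except at their initial points. If the tubes are thin enough, the only new intersections are the points where the caps cross $R_{j-1}$.

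If $j=1$, discard the caps and we are done. If $j>1$, let $C'$ be the union of $C$, $R_j$, the tubes and the capped tori. This set misses $R_0\cup\dots\cup R_{j-2}$. It meets each disk of $R_{j-1}$ in finitely many points and disjoint arcs, and no arc has both ends on the boundary of that disk. By induction, applied to $R_0\cup\dots\cup R_{j-1}$ and $C'$, the caps can be turned into gropes of height $j-1$ without creating intersections. The tubed tori are then the bases of the required gropes.
\end{proof}

\begin{proposition}\label{prop:convert}
Let $R$ be a relative tower of height $k\ge1$ on a surface $A\subseteq W$ with a normal framing.
\begin{enumerate}[leftmargin=0.9cm,font=\upshape]
\item Every neighbourhood of $R$ contains a properly embedded $A$-like grope of height $k$.
\item Suppose that $V$ is a collection of ordinary Whitney disks such that $R\cup V$ is a tower of height $k+1$. Then every neighbourhood of $R\cup V$ contains a properly embedded $A$-like grope of height $k+1.5$.
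\end{enumerate}
In both cases the boundary of the grope is $J(R)$ in $Y$ and agrees with $\partial A$ elsewhere, and the given framing of this boundary extends over the base. The surface $A$ is altered only near the fixed sides of $R_1$.
\end{proposition}

\begin{proof}
Put $h=k$ in case (1) and $h=k+1.5$ in case (2). We first replace the disks of $R_k$ with disjoint gropes of height $h$ that have the same framed boundaries and are otherwise disjoint from the lower stages. In case (1) this is Lemma~\ref{lem:clifford}, applied to all the double points of $R_k$.

In case (2), use that lemma to replace $V$ with disjoint gropes of height $k+1$. For each pair of double points of $R_k$, choose one of the two Whitney arcs and tube the other sheet along it, using a tube much thinner than all the Clifford tori. This makes $R_k$ embedded. Each new handle has a curve $b$ running along the tube and back along the other Whitney arc. It bounds the corresponding grope of height $k+1$, with a thin strip trimmed off. The normal direction to $b$ in the tubed surface is the Whitney framing, so this grope is correctly framed.

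The dual curve $a$ is a meridian of the tube and bounds a framed normal disk of $R_k$. Push the interior of this disk off the Whitney arc, in a direction tangent to $R_k$, so that its only interior intersection is one transverse point with $R_k$. Apply Lemma~\ref{lem:clifford} to $R$ at these points. For $C$ take the union of the gropes already built, the tubes, the small disks removed at their ends, and the normal disks. The curves $a$ now bound gropes of height $k$, and we have reached height $k+1.5$.

We now work down the tower. Suppose that the disks of $R_j$, with $j\ge1$, have been replaced with gropes of height $h$ as above. Perform the relative Whitney trick on $R_{j-1}$, gluing in two parallel copies of each grope in place of two parallel copies of the disk. The direction of the push-off can be adjusted in a collar to be the prescribed one along the fixed sides, since these form an arc.

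All double points of $R_{j-1}$ disappear. None are created, because the parallel copies are disjoint from one another and their interiors miss the stages below $R_j$. So $R_{j-1}$ has become an embedded $R_{j-1}$-like grope of height $h$, with its own fixed sides unchanged. The gropes have the same framed boundaries as the disks they replaced, so the effect in $Y$, including framings, is that of the usual trick. After the step $j=1$ we have the required grope.
\end{proof}

\section{Every link in a homology sphere is grope concordant to a link in $S^3$}\label{sec:davis}

When the link in $Y$ is allowed to change, relative towers of every height exist. The following argument is that of Davis~\cite[Section 4]{Davis}. We include it because Section~\ref{sec:backwards} modifies the same idea.

\begin{lemma}\label{lem:exist}
Let $Y$ be a boundary component of $W$ such that $\pi_1(Y)\to\pi_1(W)$ is onto. Let $A\subseteq W$ be a properly immersed surface, each component of which meets $Y$. For every $k$, after finger moves, $A$ is the bottom stage of a relative tower of height $k$.
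\end{lemma}

\begin{proof}
Suppose that $R=R_0\cup\dots\cup R_j$ has been built, and write $R'$ for the union of the stages below $R_j$. Assume inductively that $\pi_1(Y\sm R')\to\pi_1(W\sm R')$ is onto. For $j=0$ this is the hypothesis. Let $\Pi=\pi_1(W\sm R)$, let $H\le \Pi$ be the image of $\pi_1(Y\sm R)$, and let $K$ be the kernel of $\Pi\to\pi_1(W\sm R')$. Then $\Pi=HK$.

The group $K$ is normally generated by meridians of the components of $R_j$. These may be chosen in $H$, as every component meets $Y$. Modulo $[K,K]$, any conjugate of such a meridian is a conjugate by an element of $H$. Therefore $\Pi=H[K,K]$.

The group $\Pi$ is finitely generated, and $[K,K]$ is normally generated by commutators of conjugates of meridians. So $H$ surjects onto the quotient of $\Pi$ by finitely many such commutators. Each of them can be killed by a finger move on $R_j$ in $W\sm R'$~\cite{Casson}. After these moves, $\pi_1(Y\sm R)\to\pi_1(W\sm R)$ is onto.

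For each double point of $R_j$, choose arcs to $Y$ in its two sheets, all disjoint from one another. Push their union off $R$ to get an arc in $W\sm R$ with ends in $Y$. By surjectivity, this arc is homotopic relative to its ends to an arc in $Y\sm R$. In general position these homotopies are the relative Whitney disks of a stage $R_{j+1}$.
\end{proof}

\begin{reptheorem}{thm:davis}
Let $L$ be a link in a homology sphere $Y$ and let $h\ge1$. Then $L$ is height $h$ grope concordant to a link in $S^3$, in a simply connected homology cobordism from $Y$ to $S^3$.
\end{reptheorem}

\begin{proof}
Remove an open ball from $X_Y$ to get a simply connected homology cobordism $W$. The components of $L$ are joined to those of an unlink in $S^3$ by a union $A$ of immersed annuli. Apply Lemma~\ref{lem:exist} with free sides in $S^3$ and with $k\ge h$. Proposition~\ref{prop:convert}(1) gives an $A$-like grope of height $k$ joining $L$ to the link $J(R)\subseteq S^3$.
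\end{proof}

\section{Running the relative Whitney trick backwards}\label{sec:backwards}

We begin with the definition of solvability. Let $A$ be a properly embedded surface in a $4$-manifold $Z$, and put $G=\pi_1(Z\sm A)$. An \emph{$n$-surface} is a closed, connected, framed immersed surface in $Z\sm A$, joined by a path to the base point, whose fundamental group maps into $G^{(n)}$. Such surfaces have intersection numbers $\lambda_n$ in $\Z[G/G^{(n)}]$. They have self-intersection numbers $\mu_n$ in the quotient of this group by all $g-g^{-1}$; see \cite[Section 7]{COT}.

\begin{definition}\label{def:solvable}
An \emph{$n$-system} of rank $r$ for $(Z,A)$ is a collection of $n$-surfaces $\ell_1,\dots,\ell_r$, $d_1,\dots,d_r$ with
\[
\lambda_n(\ell_i,\ell_j)=0,\qquad \mu_n(\ell_i)=0,\qquad \lambda_n(\ell_i,d_j)=\delta_{ij}.
\]
An \emph{$n$-solution} for a link $L$ in a homology sphere $Y$ consists of a $4$-manifold $Z$ with $\partial Z=Y$ and $H_1(Z)=0$, disjoint embedded disks $A\subseteq Z$ bounded by $L$, and an $n$-system that represents a basis of $H_2(Z)$. It is an \emph{$(n+0.5)$-solution} if the $\ell_i$ are also $(n+1)$-surfaces on which $\lambda_{n+1}$ and $\mu_{n+1}$ vanish. A link with an $h$-solution is \emph{$h$-solvable}.
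\end{definition}

In \cite[Section 8]{COT} the definition is phrased in terms of the exterior of $A$, which is a spin manifold bounded by the zero surgery on $L$. One recovers $Z$ by attaching $2$-handles along meridians. The spin condition corresponds to our requirement that the surfaces be framed.

The goal of this section is the following.

\begin{proposition}\label{prop:surgery}
Let $n\ge1$. Let $Z$ be a $4$-manifold with $H_1(Z)=0$, let $A\subseteq Z$ be a properly embedded surface without closed components, and suppose that $(Z,A)$ has an $n$-system of rank $r\ge0$. Then interior surgeries turn $Z$ into a simply connected manifold $Z'$ with $\chi(Z')=\chi(Z)-2r$ that contains an $A$-like grope of height $n+1.5$. This grope is obtained by replacing small disks of $A$ with gropes having the same framed boundaries.
\end{proposition}

We first derive the two applications. Both use the following consequence of duality: if a $4$-manifold is simply connected, then its second homology is free, with rank determined by the Euler characteristic and the number of boundary components.

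\begin{proof}[Proof of Theorem~\ref{thm:main} for integer $h$, assuming Proposition~\ref{prop:surgery}]
Apply the proposition to an $h$-solution. Since $\chi(Z)=1+2r$, the manifold $Z'$ is contractible. Hence it is $X_Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homology}, assuming Proposition~\ref{prop:surgery}]
Let $\Omega$ be the given grope of height $h$ in the homology cobordism or homology ball $X$. Let $N$ be a regular neighbourhood of the curves along which the stages of $\Omega$ are attached to one another. It is a union of $1$-handlebodies in the interior of $X$. Thus $Z=X\sm\operatorname{int}N$ has $H_1(Z)=0$, and $A=\Omega\cap Z$ is a properly embedded surface without closed components.

Apply the proposition to the empty system, with $n\ge h$, and put $X'=Z'\cup N$. Then $X'$ is simply connected and has the same boundary and Euler characteristic as $X$. So it is again a homology cobordism or homology ball. By Remark~\ref{rmk:substitute}, it contains a grope of height $h$ with the same boundary as $\Omega$.
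\end{proof}

\subsection{Preparations}

The first lemma is slightly stronger than we need here, with a view to Section~\ref{sec:special}.

\begin{lemma}\label{lem:simply}
Suppose that $H_1(Z)=0$ and that $(Z,A)$ has an $n$-system. Then $Z$ can be made simply connected by surgery on circles in $Z\sm A$, without changing $G/G^{(n+1)}$. Each surgery adds one pair $\ell,d$ to the system. These are embedded $(n+1)$-surfaces that meet once and miss all other members of the system.
\end{lemma}

\begin{proof}
The group $\pi_1(Z)$ is a perfect quotient of $G$, so it is generated by the images of finitely many elements of $G^{(n+2)}$. Each of these is represented by the boundary of a connected surface $Q_k\subseteq Z\sm A$ whose fundamental group maps into $G^{(n+1)}$. Taking the $Q_k$ to be thin neighbourhoods of graphs, we may assume that they are disjointly embedded and miss the system.

Perform surgery on each $\partial Q_k$ with the framing determined by $Q_k$. Let $\ell$ be the belt sphere, and let $d$ be $Q_k$ closed up with a core disk. The effect on $G$ is to kill elements of $G^{(n+2)}$.
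\end{proof}

When $Z$ is simply connected, $G$ is normally generated by meridians of $A$. Being finitely generated, it is generated by finitely many based meridians. Choose their basing paths to form an embedded tree that misses the system, and let $B$ be a thin regular neighbourhood of this tree. Then $B$ is a $4$-ball meeting $A$ in standard disks, and the free group
\[
F=\pi_1(B\sm A)\cong\pi_1(\partial B\sm A)
\]
on the chosen meridians maps onto $G$. We call $B$ a \emph{meridian ball}.

Next we describe the reverse of the relative Whitney trick. Call a relative tower of height $n$ \emph{clean} if $R_n$ has no double points. Stages are allowed to be empty.

\begin{lemma}\label{lem:reverse}
Let $R\subseteq W$ be a clean relative tower of height $n$ with free sides in $Y$, and suppose that $\pi_1(Y\sm R)\to\pi_1(W\sm R)$ is onto. Let $j<n$. Let $m,m'\in\pi_1(W\sm R)$ be arbitrarily based meridians of components of $R_j$ that meet $Y$. Then $R$ extends to a clean relative tower $R'$ in $W'=W\cup (Y\times[-1,1])$, with free sides in $Y'=Y\times\{1\}$ and with one new disk $\Delta\subseteq R'_{j+1}$, such that:
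\begin{enumerate}[leftmargin=0.9cm,font=\upshape]
\item $\pi_1(W\sm R)\to\pi_1(W'\sm R')$ is an isomorphism, and $\pi_1(Y'\sm R')$ maps onto this group;
\item a meridian of $\Delta$ has the same normal closure as $[m,m']$;
\item $J(R')$ and $J(R)$ are isotopic framed links.
\end{enumerate}
\end{lemma}

\begin{proof}
By surjectivity, $m$ and $m'$ are represented by meridians in $Y$, based along paths in $Y\sm R$. In general position these two paths form an embedded arc $\beta$ joining two strands of $R_j\cap Y$. Choose coordinates $(x,y,z)$ on a ball around $\beta$ in which the strands are $\{(x,0,-1)\}$ and $\{(0,y,0)\}$, and $\beta$ lies on the $z$-axis.

Extend $R$ over the collar as a product, except that we move the first strand in the $xz$-plane, relative to the boundary of the ball, so that near $x=0$ it is $\{(x,0,t)\}$ at time $t\in[-1,1]$. This creates one double point, at $t=0$. It has the embedded relative Whitney disk
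\[
\Delta=\{(0,0,z,t): 0\le z\le t\le 1\},
\]
whose interior misses everything else. Let $R'$ be the resulting tower.

Write $C_t$ for the complement of $R'$ in $Y\times\{t\}$. For $t>0$, collapsing the arc $\Delta\cap(Y\times\{t\})$ identifies $C_t$ with $C_0$, so the $C_t$ with $t\ge0$ form a product. The $C_t$ with $t<0$ also form a product. Hence $W\sm R\to W'\sm R'$ is a homotopy equivalence. Under this equivalence $C_1\cong C_0$ corresponds to $C_{-1}\sm\beta$, whose fundamental group maps onto that of $C_{-1}$. This proves (1).

The same argument shows that in the product of the ball with $[-1,1]$, the complement of $R'$ has free fundamental group on $m,m'$. Filling $\Delta$ back in gives the complement of a transverse double point, whose group is $\Z^2$. So a meridian of $\Delta$ normally generates the commutator subgroup of this free group, which proves (2).

For (3), the tricks along stages above $j+1$ do not affect the ball, and neither do the tricks along the other disks of stage $j+1$. The trick along $\Delta$ uses the constant push-off direction $\partial_x$, so it moves the first strand back in the $xz$-plane to where it started. From then on, the processes that define $J(R')$ and $J(R)$ agree.
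\end{proof}

Finally, we need the sphere embedding theorem of Freedman-Quinn~\cite[Section 5.1]{FQ}, in the form proved by Powell-Ray-Teichner~\cite[Theorem B]{PRT}. It holds for all good groups, which include the solvable groups.

\begin{theorem}\label{thm:sphere}
Let $U$ be a $4$-manifold, not necessarily compact, with solvable fundamental group. Let $f_1,\dots,f_r,g_1,\dots,g_r$ be framed immersed spheres in $U$ such that, over $\Z[\pi_1(U)]$, we have $\lambda(f_i,f_j)=0$, $\mu(f_i)=0$ and $\lambda(f_i,g_j)=\delta_{ij}$. Then the $f_i$ are homotopic to disjointly embedded framed spheres $S_i$, and the $g_i$ to framed immersed spheres $S_i^*$, such that $S_i\cap S_j^*$ is one transverse point if $i=j$ and is empty otherwise.
\end{theorem}

\subsection{Proof of Proposition~\ref{prop:surgery}}

Each surgery in Lemma~\ref{lem:simply} raises $\chi(Z)$ by two and $r$ by one, so we may assume that $Z$ is simply connected. Fix a normal framing of $A$ and a meridian ball $B$.

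\emph{Step 1: an infinite tower.} Put $W^0=Z\sm\operatorname{int}B$. Regard $A\cap W^0$ as a clean relative tower $R^0$ of height $n$, with empty upper stages and with $\partial B$ in the role of $Y$. By van Kampen's theorem $\pi_1(W^0\sm R^0)=G$, and $\pi_1(\partial B\sm R^0)$ maps onto this group.

Repeated use of Lemma~\ref{lem:reverse} gives an increasing sequence of clean relative towers $R^i\subseteq W^i$. Each has $\pi_1(W^i\sm R^i)=G$, and each $J(R^i)$ is the framed unlink $A\cap\partial B$. At any moment there are only countably many choices of $(j,m,m')$. By a diagonal enumeration we may arrange that every choice that ever becomes available is eventually made.

Let $R^\infty\subseteq W^\infty$ be the union. The tower $R^\infty$ is locally finite, so it is closed in $W^\infty$. Let $M_j\le G$ be the normal closure of the meridians of its $j$th stage. We have $M_0=G$. For $j<n$, the group $[M_j,M_j]$ is normally generated by the commutators $[m,m']$ that we have used. So $M_{j+1}=[M_j,M_j]$ by Lemma~\ref{lem:reverse}(2), and $M_n=G^{(n)}$. Let
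\[
U=\operatorname{int}W^\infty\sm (R_0^\infty\cup\dots\cup R^\infty_{n-1}).
\]
Filling in the top stage kills exactly $M_n$. Hence $\pi_1(U)=G/G^{(n)}$, which is solvable. The top stage meets $U$ in a locally finite union $D$ of disjoint, properly embedded open disks.

\emph{Step 2: embedded spheres.} The surfaces $\ell_i,d_i$ lie in $W^0$, so they miss $D$, and all their loops are nullhomotopic in $U$. Surger each of them along framed immersed disks in $U$, bounded by half of a symplectic basis, to obtain a framed immersed sphere. Each disk is used twice, with opposite orientations. The two copies contribute the same group elements to intersection numbers, because the dual curve is nullhomotopic. Therefore all intersection and self-intersection numbers over $\Z[\pi_1(U)]$ are unchanged.

Theorem~\ref{thm:sphere} now gives embedded spheres $S=\bigcup S_i$ with geometric duals $S^*=\bigcup S_i^*$ in $U$. Each of these spheres has intersection number $0\in\Z[\pi_1(U)]$ with each disk of $D$.

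\emph{Step 3: clearing the top stage.} We make $D$ disjoint from $S\cup S^*$ by the usual procedure for separating two surfaces; cf.~\cite[Section 1.1]{ST}. All moves take place in a compact subset of $U$.

Pair the points of $D\cap S$ by Whitney disks with disjointly embedded boundaries. Tube these into parallel copies of $S^*$ so that their interiors miss $S$. Make them disjointly embedded by pushing their double points off the boundary arcs that lie on $D$. Then remove each intersection of $D$ with their interiors by a finger move of $D$ across the same arcs. The Whitney moves are now an ambient isotopy carrying $D$ off $S$.

Next pair the points of $D\cap S^*$ by Whitney disks, again tubed off $S$. Clear their interiors of $D$ by further finger moves of $D$ into itself, and perform the Whitney moves on $S^*$. The spheres $S^*$ remain framed geometric duals to $S$, and they now miss $D$.

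In total, $D$ has changed by finitely many finger moves and an isotopy. The arc guiding each finger move can be perturbed off the Whitney disks of the earlier ones. So the double points of $D$ are paired by disjoint Whitney disks $V\subseteq U$ whose interiors miss $D$. Tube $V$ into parallel copies of $S^*$ to make it disjoint from $S$. The disks $V$ may now be immersed, but they are still framed and their interiors still miss $D$.

\emph{Step 4: running the trick forwards.} Choose $i$ so large that $S$, $S^*$, $V$ and all changes made to $D$ lie in the interior of $W^i$. Let $R$ be the tower $R^i$ with its top stage modified as in Step 3. Framed boundaries have not changed, so $J(R)=J(R^i)$ is the framed unlink $A\cap\partial B$.

The tower $R\cup V$ misses $S$. By Proposition~\ref{prop:convert}(2), there is an $(A\cap W^0)$-like grope of height $n+1.5$ in $W^i\sm S$ that contains $A\cap W^0$ and ends in this unlink. Glue $(B,A\cap B)$ back in. As $W^i$ is $W^0$ with a collar attached, we obtain an $A$-like grope of the required form in $Z\sm S$.

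The geometric duals show that $Z\sm S$ is simply connected. Surgery on the $r$ spheres of $S$ therefore gives the required manifold $Z'$. \qed

\section{Special solutions and gropes of integer height}\label{sec:special}

For an $n$-surface $d$ with a symplectic basis of based curves $a_k,b_k$, the class from the introduction is
\[
\theta(d)=\sum_k a_k\wedge b_k\in(\Lambda^2\A)_G,\qquad \A=G^{(n)}/G^{(n+1)}.
\]
It vanishes if $d$ is an $(n+1)$-surface. Given a special solution, we will construct the first two stages of a grope and then add the others one at a time. We start with this last step.

\subsection{Adding stages to a grope}

\begin{lemma}\label{lem:kernel}
Let $\Pi'\to\Pi$ be a surjection of groups and let $P$ be the preimage of $\Pi^{(m)}$. If the kernel is contained in $[P,P]$, then $P=(\Pi')^{(m)}$.
\end{lemma}

\begin{proof}
The group $P$ is generated by $(\Pi')^{(m)}$ and the kernel. So $P/(\Pi')^{(m)}$ is both perfect and solvable, and hence trivial.
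\end{proof}

Recall the transverse surfaces of \cite[Chapter 2]{FQ}. Suppose that surfaces $P$ and $Q$ of a grope are attached along dual curves $a$ and $b$ of the previous stage. The normal circle bundle of that stage over a parallel copy of $b$ is the \emph{rim torus} for $P$. It is framed and meets the grope in one point, which lies in $P$. Surgering it along two parallel copies of $Q$ gives a closed framed surface $P^\dagger$, with a symplectic basis consisting of push-offs of curves on $Q$. If $P$ and $Q$ belong to the top stage, then $P^\dagger$ also meets the grope in just one point. In that case:
\begin{equation}\label{eq:meridian}
\text{a meridian of $P$ is a product of commutators of push-offs of curves on $Q$,}
\end{equation}
for suitable basing paths in the complement of the grope.

Let $\Omega$ be a grope of integer height at least $2$ in a $4$-manifold $M$. Say that $\Omega$ has \emph{depth $m$} if the meridians of its top stage and the push-offs of its tips all lie in $\pi_1(M\sm\Omega)^{(m)}$.

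\begin{lemma}\label{lem:extend}
A grope of height $k\ge2$ and depth $m\ge1$ extends to a grope of height $k+1$ and depth $m-1$.
\end{lemma}

\begin{proof}
Put $\Pi=\pi_1(M\sm\Omega)$. Each tip bounds an immersed surface with interior in $M\sm\Omega$ and with a symplectic basis of curves in $\Pi^{(m-1)}$. Correct the framings by boundary twists. This creates intersections with surfaces $P$ of the top stage of $\Omega$, which we remove by tubing into parallel copies of the $P^\dagger$.

Now remove each double point among the new surfaces by tubing one sheet along the other into a rim torus. Use rim tori of small and distinct radii, so that they are disjoint. The curves added by both kinds of tubing are meridians of the top stage of $\Omega$ or push-offs of its tips, so they lie in $\Pi^{(m)}$. We obtain a grope $\Omega'$ of height $k+1$ whose tips lie in $\Pi^{(m-1)}$.

The kernel of the surjection $\pi_1(M\sm\Omega')\to\Pi$ is normally generated by meridians of the new stage. By \eqref{eq:meridian} and Lemma~\ref{lem:kernel}, the preimage of $\Pi^{(m-1)}$ is $\pi_1(M\sm\Omega')^{(m-1)}$. This preimage contains the new meridians and the push-offs of the new tips.
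\end{proof}

\subsection{The characterization}

\begin{reptheorem}{thm:special}
Let $n\ge0$ be an integer. A link in a homology sphere $Y$ bounds a grope of height $n+2$ in $X_Y$ if and only if it has a special $n$-solution.
\end{reptheorem}

\begin{proof}
Suppose first that the grope exists. We follow the construction of \cite[Theorem 8.11]{COT}. Let $P_i$ and $Q_i$ be the second stage surfaces attached to the basis curves $a_i$ and $b_i$ of the base. Push $a_i$ slightly into $P_i$ and perform surgery on the resulting circle, with the framing determined by $P_i$. Call the new manifold $Z$. In $Z$, the surface $P_i$ splits into a framed disk bounded by $a_i$ and a closed framed surface $\ell_i$. Compressing the base along these disks gives disks $A$ bounded by the link.

Let $d_i=P_i^\dagger$, built from a rim torus wide enough to cross $P_i$ beyond the surgery circle. The surfaces $\ell_i,d_i$ are embedded, framed and disjoint from $A$. Their only intersections are single points $\ell_i\cap d_i$, so they form a basis of $H_2(Z)$. They are $n$-surfaces because the upper stages of the grope miss $A$. Finally, $d_i$ contains two oppositely oriented copies of $Q_i$ whose basis curves differ by conjugation. Their contributions to $\theta(d_i)$ cancel, so the solution is special.

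Conversely, take a special $n$-solution. By Lemma~\ref{lem:simply} we may assume that $Z$ is simply connected. Choose a meridian ball $B$. Let $K$ be the kernel of $F\to G$, and let $N=F^{(n)}K$ be the preimage of $G^{(n)}$.

\emph{Step 1: the meaning of $\theta(d_i)=0$.} Put $E=Z\sm A$ and $E_B=B\sm A$. Since the $\ell_j$ miss $B$, counting intersections defines $F$-equivariant homomorphisms
\[
\lambda_n(-,\ell_j)\colon\pi_2(E,E_B)\to\Z[G/G^{(n)}].
\]
Homotope the basis curves $a_k,b_k$ of $d_i$ into $E_B$. The $2$-cell of $d_i$ then gives an element $e_i\in\pi_2(E,E_B)$ with $\lambda_n(e_i,\ell_j)=\delta_{ij}$ and $\partial e_i=\prod_k[a_k,b_k]\in[N,N]$.

As $N$ is free, the commutator map identifies $\Lambda^2H_1(N)$ with $[N,N]/[N,[N,N]]$. Also $\A$ is the quotient of $H_1(N)$ by the image of $K$, and $[N,N]=F^{(n+1)}[N,K]$. Taking coinvariants gives
\[
(\Lambda^2\A)_G\cong \frac{[N,N]}{[F,[N,N]]\,[N,K]}=\frac{[N,N]}{[F,F^{(n+1)}]\,[N,K]},
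\]
and $\theta(d_i)$ corresponds to $\partial e_i$.

For $u\in N$ and $e\in\pi_2(E,E_B)$, the element $(u\cdot e)e^{-1}$ has boundary $[u,\partial e]$. It has zero intersection with every $\ell_j$ and is trivial in $H_2(Z,B)$. The image of $\partial$ is $K$, so these boundaries generate $[N,K]$. After multiplying $e_i$ by such elements and their inverses, we may therefore assume that $\partial e_i\in[F,F^{(n+1)}]$. All the $\partial e_i$ then lie in the normal closure of finitely many commutators $[x,u]$, where $x$ is one of the meridians generating $F$ and $u\in F^{(n+1)}$.

\emph{Step 2: making the duals spherical.} For each of these commutators, choose a thin embedded surface $Q\subseteq E_B$ with $\partial Q$ representing $u$ and with basis curves in $F^{(n)}$. Choose these surfaces disjointly. Drag $Q$ along the basing path of $x$ until a short arc of $\partial Q$ lies on $A$, and attach an oriented tube to $A$ along the rest of $\partial Q$. The cross-section of the tube is spanned by the inward direction of $Q$ and by a nowhere zero normal field of $Q$ that is tangent to $A$ along the short arc.

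Call the tubed surface $\Sigma$. One curve of each new handle bounds a cross-section of the tube, and the dual curve bounds what remains of $Q$. Both are correctly framed. So $\Sigma$ is the base of a grope of height $2$ whose second stage lies in $B$.

Each tube imposes the relation $x=uxu^{-1}$ on $F$ and on $G$~\cite{Boyle}. Hence $\pi=\pi_1(Z\sm\Sigma)$ satisfies $\pi/\pi^{(n)}=G/G^{(n)}$, and $\partial e_i$ is nullhomotopic in $B\sm\Sigma$. By general position the $e_i$ miss the tubes. They therefore close up to immersed spheres $s_i\subseteq Z\sm\Sigma$ with $\lambda_n(s_i,\ell_j)=\delta_{ij}$ and $[s_i]=[d_i]\in H_2(Z)$.

\emph{Step 3: embedding the spheres.} Since $d_i\cdot d_j=0$, we may add local kinks to make the $s_i$ framed, and then apply Theorem~\ref{thm:sphere} in the simply connected manifold $Z$. The duals are spheres homologous to the $\ell_i$. So the $s_i$ are homotopic in $Z$ to disjoint framed embedded spheres with simply connected complement. The normal Euler numbers agree, so the homotopy can be taken to consist of finger moves followed by Whitney moves along disjointly embedded Whitney disks, up to isotopy~\cite[Sections 1.6 and 1.7]{FQ}, \cite[Section 2]{KPRT}. The finger moves can be chosen to miss $\Sigma$.

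Remove each point where $\Sigma$ crosses one of these Whitney disks by a Clifford move on $\Sigma$. Use small tori, and arcs that avoid the $\ell_j$ and the second stage. Add the caps of the tori to the second stage. A neighbourhood of each capped torus and its arc is a ball in which $\Sigma$ has been connect summed with an unknotted torus. Paths on the $s_i$ and the $\ell_j$ can avoid these balls. So $\pi$ and the numbers $\lambda_n(s_i,\ell_j)$ are unchanged.

The Whitney moves can now be performed in $Z\sm\Sigma$. They give disjoint framed embedded spheres $S_i\subseteq Z\sm\Sigma$ with $\lambda_n(S_i,\ell_j)=\delta_{ij}$, such that the complement of $S=\bigcup S_i$ in $Z$ is simply connected.

\emph{Step 4: clearing the second stage.} The double points among the $\ell_j$ cancel in pairs over $\Z[\pi/\pi^{(n)}]$. So do the points of $\ell_j\cap S_i$, apart from one point when $i=j$. Remove each pair by tubing the sheet of $\ell_j$ along an arc in the other sheet. Each new handle has one curve that is nullhomotopic in $Z\sm\Sigma$ and one that lies in $\pi^{(n)}$. The $\ell_j$ are now disjointly embedded $n$-surfaces, geometrically dual to the $S_i$, and they still miss the grope.

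Tube the second stage along $S$ into parallel copies of the $\ell_j$. This gives a grope $\Omega$ of height $2$ in $Z\sm S$, with base $\Sigma$ and with tips in $\pi^{(n)}$. Let $M$ be the complement of a thin open tubular neighbourhood of $S$.

The kernel of the surjection $\pi_1(M\sm\Omega)\to\pi$ is normally generated by the meridians of the second stage and of the $S_i$. All of these are products of commutators of elements that map into $\pi^{(n)}$. For the former this is \eqref{eq:meridian}. For the latter, use one more parallel copy of $\ell_i$, punctured where it meets $S_i$. By Lemma~\ref{lem:kernel}, the grope $\Omega\subseteq M$ has depth $n$.

Applying Lemma~\ref{lem:extend} $n$ times extends $\Omega$ to a grope of height $n+2$ in $M$. Surgery on $S$ gives a simply connected manifold with Euler characteristic $1$ that contains $M$. This manifold is $X_Y$.
\end{proof}

We can now finish the proof of the first main result.

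\begin{reptheorem}{thm:main}
Let $h\in\frac12\Z$ be positive. Every $h$-solvable link in a homology sphere $Y$ bounds a grope of height $h+1.5$ in $X_Y$.
\end{reptheorem}

\begin{proof}
The integer case was proved in Section~\ref{sec:backwards}, so take an $(n+0.5)$-solution. Lift each $\mu_n(d_i)$ to an element $c_i\in\Z[G/G^{(n)}]$. By tubing $d_i$ into parallel copies of the $\ell_j$, we get $n$-surfaces representing
\[
d_i'=d_i-c_i\,\ell_i-\sum_{j<i}\lambda_n(d_i,d_j)\,\ell_j.
\]
Both $\lambda_n$ and $\mu_n$ vanish on the $d_i'$, and $\lambda_n(d_i',\ell_j)=\delta_{ij}$. So we have an $n$-solution in which the $\ell_j$ play the role of the duals. It is special, because the $\ell_j$ are $(n+1)$-surfaces and $\ell_i\cdot\ell_j=0$. Theorem~\ref{thm:special} gives a grope of height $n+2=h+1.5$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
By Theorem~\ref{thm:special}, it suffices to make a $1$-solution of a knot special. Tubing the $d_i$ into copies of the $\ell_j$ as above, we may assume that $d_i\cdot d_j=0$.

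The group $G/G^{(1)}$ is infinite cyclic, generated by a meridian $x$. So $\A=G^{(1)}/G^{(2)}$ is a finitely generated $\Z[t^{\pm1}]$-module, with $t$ acting as conjugation by $x$, and $(t-1)\A=\A$. By the determinant trick there is a Laurent polynomial $p(t)=\sum_e p_et^e$ with $p(1)=1$ and $p(t)\A=0$.

Choose elements $a_1,\dots,a_q\in G^{(1)}$ that generate $\A$. Take the connected sum of $Z$ with $q$ copies of $S^1\times S^3$, with generators $y_1,\dots,y_q$. Then perform surgery on circles representing
\[
a_k^{-1}\prod_e x^{-e}y_k^{p_e}x^{e},\qquad k=1,\dots,q,
\]
all away from the slice disk and the system. Since $p(1)=1$, each $y_k$ becomes nullhomologous in the complement of the disk, and the homology of $Z$ is unchanged. So the same surfaces give a new $1$-solution.

In the new module $a_k=p(t^{-1})y_k$. For any $a$ in the image of the old module, we therefore have
\[
a_k\wedge a=p(t^{-1})y_k\wedge a=y_k\wedge p(t)a=0
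\]
in the coinvariants. Every $\theta(d_i)$ is a sum of such terms, so the new solution is special.
\end{proof}

\end{document}
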